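\documentclass[preprint]{elsarticle}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\Fr}{\mathop{\rm Fr}\nolimits}
\newcommand{\slope}{\mathop{\rm slope}\nolimits}

\begin{document}

\begin{frontmatter}
\title{An effective form of Abhyankar's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$.
Raynaud and Harbater determined which finite groups $G$ are Galois groups of \'etale covers of a given affine $k$-curve.
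We prove that the cover can be chosen so that its upper ramification jumps are bounded explicitly in terms of a Sylow $p$-subgroup of $G$ and the logarithm of its index.
For the affine line, examples show that the bound is sharp up to a factor depending only on $p$.
It follows that every quasi-$p$ group $G$ is the Galois group of an \'etale cover of the affine line of genus less than $|G|^2$; the exponent $2$ is best possible.
When the Sylow $p$-subgroup is cyclic, we realize every possible filtration on it whose first jump exceeds an explicit multiple of $\log |G|$.
\end{abstract}
\end{frontmatter}

\section{Introduction}

We study how much wild ramification is needed to realize a finite group as a Galois group over an algebraically closed field $k$ of characteristic $p>0$.
For a finite group $G$, let $p(G)$ be the subgroup generated by the $p$-subgroups of $G$. The group is {\it quasi-$p$} if $G=p(G)$.
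Abhyankar's conjecture \cite{Ab}, proved by Raynaud \cite{Ra} and Harbater \cite{Ha}, says that $G$ is the Galois group of a connected \'etale cover of a $k$-curve of genus $g$ with $r \geq 1$ punctures if and only if $G/p(G)$ can be generated by $2g+r-1$ elements.
This statement gives no information about the ramification filtrations at the punctures, and hence none about the genus of the cover.
We bound both.

The {\it conductor} of a Galois cover at a point is the largest jump of its ramification filtration in the upper numbering.
For a finite $p$-group $S$, let $z(S)$ be the length of the Zassenhaus filtration of $S$ (Section \ref{Szass}).
Always $z(S) \leq |S|/p$, and $z(S)=p^{e-1}$ if $S$ is abelian of exponent $p^e>1$.
The main result, proved in Section \ref{Sbound}, is:

\begin{theorem} \label{Tmain}
Let $X$ be a smooth projective connected $k$-curve of genus $g$, let $B \subset X$ be a set of $r \geq 1$ points, and let $x_0 \in B$.
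Let $G$ be a finite group such that $G/p(G)$ can be generated by $2g+r-1$ elements.
Let $S$ be a Sylow $p$-subgroup of $G$ and let $n=\lfloor \log_{p+1}[p(G):S] \rfloor$.
Then there is a connected $G$-cover of $X$, \'etale outside $B$ and tame outside $x_0$, whose conductor at $x_0$ is at most
$$z(S)\,(2g+r+2p^2n).$$
\end{theorem}

\begin{corollary} \label{Cgenus}
Every quasi-$p$ group $G$ is the Galois group of a connected cover $Y \to \PP^1$, \'etale over $\Aff^1$, with conductor at most $z(S)(1+2p^2n)$ and with $Y$ of genus less than $|G|^2$.
\end{corollary}

In Section \ref{Sexamples} we give a family of groups, in which $z(S)$ and $n$ vary independently, whose minimal conductor is within a factor $2p^3$ of this bound.
Cyclic $p$-groups show that the exponent $2$ in the genus bound cannot be lowered.

Our second theorem shows that, for cyclic $S$, the local conditions on the upper jumps (see \cite{OP}) are the only ones once the first jump is moderately large.

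\begin{theorem} \label{Tcyclic}
Let $G$ be a quasi-$p$ group with cyclic Sylow $p$-subgroup $S$ of order $p^e>1$, and let $n$ be as above.
Let $u_1<\cdots<u_e$ be the upper jumps of some $\ZZ/p^e$-extension of $k((t))$, and suppose $u_1>2p^2n$.
Then there is a connected $G$-cover of $\PP^1$, \'etale over $\Aff^1$, with inertia group $S$ and upper jumps $u_1,\ldots,u_e$.
\end{theorem}

The paper is arranged as follows.
Section \ref{Sframework} collects the facts we need about conductors and patching.
Section \ref{Spgroups} constructs, for any $p$-group, an analogue of the Artin--Schreier--Witt cover with controlled conductor.
Section \ref{Scritical} treats the groups that cannot be reached by patching: each of them has a cover of $\Aff^1$ with inertia $\ZZ/p$ and conductor less than $2p^2$, however large the group is.
Section \ref{Smain} assembles the general cover in a single patching step, so that no losses accumulate.

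For background on conductors of covers of the affine line, see \cite[\S 8]{HOPS}.
The minimal genus is known for some alternating groups \cite{Bo, MP}, and has been studied for extensions of a cyclic $p$-group by an elementary abelian $\ell$-group \cite{Gr, KM}.
Pries proved that all sufficiently large conductors prime to $p$ occur when $|S|=p$ \cite{Pr}.
We know of no earlier explicit bound valid for all quasi-$p$ groups.

We do not use the theorem of Raynaud and Harbater, but we owe much to its proof.
The division into three cases and Lemma \ref{Lembedded} come from \cite{Ra}, the treatment of normal $p$-subgroups goes back to Serre \cite{Se2}, and the reduction from $X$ to $\Aff^1$ follows \cite{Ha}.
The auxiliary cover and vanishing cycles formula of Section \ref{Scritical} are equal characteristic versions of those in \cite{Ra2, Ob}.
Shrinking wild inertia by pullback appears in \cite{Ku}.
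The classification of finite simple groups is used once, in Lemma \ref{Lrankone}.

\section{Framework} \label{Sframework}

\subsection{Covers and conductors}

A {\it $G$-cover} of a smooth projective curve $X$ is a finite morphism $Y \to X$ of smooth curves which is a $G$-torsor over a dense open subset.
We do not require $Y$ to be connected.
A cover with group $M \subset G$ induces a $G$-cover.
Suppose a connected $G$-cover of a $k$-curve, with given branch points, inertia groups and filtrations, exists over an algebraically closed field containing $k$.
Then one exists over $k$, by spreading out and specializing.
So we enlarge $k$ whenever convenient.

The conductor of a homomorphism from the absolute Galois group of $k((t))$ to a finite group is that of the extension it defines; it is $0$ in the tame case.
The conductor of a pair of homomorphisms is the larger of the two conductors.
A tame base change of degree $e$ multiplies the conductor by $e$.

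Let $L/k((t))$ be Galois with group $I$, conductor $\sigma$ and uniformizer $\varpi$.
For $1 \neq h \in I$, let $j(h)=v_L(h\varpi/\varpi-1)$, and let $j$ be the largest of these numbers.
By \cite[IV, \S\S 1, 3]{Se}, the different has exponent $|I|-1+\sum_{h \neq 1} j(h)$, and
\begin{equation} \label{Eherbrand}
|I|\,\sigma=j+\sum_{h \neq 1} j(h).
\end{equation}

\begin{lemma} \label{Lrh}
Let $G \neq 1$ and let $Y \to \PP^1$ be a connected $G$-cover, \'etale over $\Aff^1$, with conductor $\sigma$.
Then $G$ is quasi-$p$, the genus of $Y$ is at most $|G|\sigma/2$, and $\sigma \geq 1$.
If $\sigma=1$, then $G$ is a $p$-group and equals the inertia group.
\end{lemma}

\begin{proof}
Let $I$ be an inertia group and $P$ its Sylow $p$-subgroup.
Since $\Aff^1$ has no nontrivial connected tame covers, $G$ is quasi-$p$ and $P \neq 1$.
Let $s=\sum j(h)/|I|$.
As $\sum j(h) \leq (|P|-1)j$, equation (\ref{Eherbrand}) gives $s \leq \sigma(1-1/|P|)$.
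The Riemann--Hurwitz formula reads $(2g_Y-2)/|G|=s-1-1/|I|$.
Thus $g_Y \leq 1+|G|(\sigma-1)/2 \leq |G|\sigma/2$.
Also
$$\sigma(1-1/|P|) \geq 1+1/|I|-2/|G| \geq 1-1/|I| \geq 1-1/|P|,$$
with equality throughout only if $G=I=P$.
\end{proof}

\subsection{Cyclic wild inertia} \label{Switt}

Let $\tau:\pi_1(\Aff^1,0) \to \ZZ_p$ be given by the Witt vector equation $\Fr(y)-y=[x]$, where $[x]=(x,0,0,\ldots)$.
For a $p$-element $g$ of a finite group, let $\tau_g$ be the composite of $\tau$ with $1 \mapsto g$.
For a polynomial $f$, the class $[f]$ modulo $p^a$ has conductor at most $p^{a-1}\deg f$ at $\infty$, with equality if $p \nmid \deg f$ \cite[Thm.\ 1.1]{Ga}.
We also need the following, which is contained in \cite[Thm.\ 1.1, Prop.\ 4.3]{OP}.

\begin{theorem}[Obus--Pries] \label{TOP}
Let $L/k((1/x))$ be Galois with group $\ZZ/p^a \rtimes \ZZ/m$, where $a \geq 1$ and $p \nmid m$, and with upper jumps $u_1<\cdots<u_a$.
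\begin{description}
\item{(i)} For all $i$, both $(p-1)u_i$ and $u_i-u_1$ are integers, and $u_i \geq pu_{i-1}$ if $i>1$.
\item{(ii)} If $a=1$, then $L$ is generated by $x^{1/m}$ and a root of $y^p-y=f$, where $f$ is a linear combination of powers $x^u$ with $0<u \leq u_1$ and $u \equiv u_1 \bmod \ZZ$.
\end{description}
\end{theorem}

\subsection{Embedding problems with $p$-group kernel}

The next lemma is known; compare \cite{Ka, Ha2}.

\begin{lemma} \label{Llift}
Let $U=X-B$ with $B$ finite and nonempty, and let $E_b$ be the local field at $b \in B$.
Let $Q$ be a normal $p$-subgroup of a finite group $H$ and let $\bar\rho:\pi_1(U) \to H/Q$ be a homomorphism.
For each $b$, let $\rho_b$ be a lift to $H$ of the restriction of $\bar\rho$ to the Galois group of $E_b$.
Then $\bar\rho$ has a lift to $H$ whose restriction at each $b$ is $Q$-conjugate to $\rho_b$.
\end{lemma}

\begin{proof}
By induction we may assume that $Q$ is elementary abelian, and regard it as a local system on $U$.
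A curve over $k$ has $p$-cohomological dimension at most $1$ \cite[X, \S 5]{SGA4}.
Applying this to $U$ and to $X$ gives $H^2(U,Q)=H^2_c(U,Q)=0$.
The first vanishing gives a lift.
The second shows that $H^1(U,Q) \to \bigoplus_b H^1(E_b,Q)$ is surjective, so the lift can be adjusted as required.
\end{proof}

\subsection{Tails and patching} \label{Spatch}

A {\it tail} with group $H$ is a connected $H$-cover of $\PP^1$, \'etale over $\Aff^1$, together with a point above $\infty$.
Let $I$ be the inertia group at this point and $P$ its Sylow $p$-subgroup.
The {\it Katz--Gabber cover} of the tail is the $I$-cover of $\PP^1$ which is \'etale outside $\{0,\infty\}$, is tame at $0$, and has the same completion at $\infty$ as the tail \cite{Ka}.
Its monodromy at $0$ is a homomorphism $\theta$ from the tame inertia group onto a complement of $P$ in $I$.
We call $\theta$ the {\it type} of the tail.
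By the Schur--Zassenhaus theorem, $\theta$ is determined up to conjugacy by the tame $I/P$-extension at $\infty$.

Let $K$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value, with valuation ring $K^\circ$.
We view $K$-curves as Berkovich spaces.
Covers of a projective curve can be glued over open subsets, and the result is algebraic by GAGA.
A {\it coordinate disc} is a set $D=\{|x| \leq 1\}$, where $x$ identifies an open subset of the curve with an open disc of radius greater than $1$.
We use three standard facts.

\begin{description}
\item{(P1)} A finite \'etale cover of $K^\circ\langle x \rangle$ is determined by its reduction.
\item{(P2)} Let two covers of a neighborhood of $D$ be \'etale along $|x|=1$.
An isomorphism between them over $D$ extends over $|x|<R$ for some $R>1$ \cite[Thm.\ 3.4.1]{Be}.
\item{(P3)} Let a tail be defined over a trivially valued subfield $\kappa$ of $K$.
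Over the annulus $1<|x|<\infty$, it is isomorphic to the cover induced from its Katz--Gabber cover.
This holds because the elements of $\kappa((1/x))$ converge there.
\end{description}

\begin{lemma} \label{Linsert}
Let $M \subset G$, let $T$ be an $M$-cover of a $K$-curve, and let $D_1,\ldots,D_t$ be disjoint coordinate discs.
For each $i$, take a tail over a trivially valued subfield, with group $H_i \subset G$ and inertia group $I_i \subset M$.
Suppose that over $D_i$ the cover $T$ is induced from the Katz--Gabber cover of the $i$th tail.
Then there is a $G$-cover which is \'etale over the $D_i$ and is induced from $T$ outside them.
It is connected if some $H_i=G$, or if $T$ is connected and $G=\langle M,H_1,\ldots,H_t\rangle$.
\end{lemma}

\begin{proof}
By (P2) and (P3), the $G$-covers induced from $T$ and from the $i$th tail are isomorphic over an annulus $1<|x_i|<R$. We glue along these annuli.
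If $H_i=G$, the preimage of $D_i$ is connected, and so the cover is connected.

Now suppose that $T$ is connected.
A Katz--Gabber cover is connected over each annulus $1<|x_i|<R$, so $T$ remains connected when the preimages of the $D_i$ are removed.
The component of the glued cover containing this connected set is stable under $M$ and under each $H_i$.
\end{proof}

\section{Covers of affine space with $p$-group monodromy} \label{Spgroups}

\subsection{The Zassenhaus filtration} \label{Szass}

Let $S$ be a finite $p$-group and let $\fa$ be the augmentation ideal of $\FF_p[S]$. It is nilpotent.
The {\it Zassenhaus filtration} of $S$ consists of the subgroups $S_w=S \cap (1+\fa^w)$ for $w \geq 1$.
Let $z(S)$ be the largest $w$ with $S_w \neq 1$, and put $z(1)=0$.

By the formula of Jennings and Lazard, $S_w=\prod_{ip^j \geq w}\gamma_i(S)^{p^j}$, where $\gamma_i(S)$ is the lower central series \cite[Ch.\ 11--12]{DDMS}.
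Thus $z(S)$ is the largest number $ip^j$ with $\gamma_i(S)^{p^j} \neq 1$.
For such $i$ and $j$ one has $|S| \geq p^{i+j}$, and so $z(S) \leq |S|/p$.

\subsection{Two bounds}

Let $R$ be an integral domain of characteristic $p$, and let $\Fr$ act on $\FF_p[S] \otimes R$ through the second factor.
For $A \in 1+\fa \otimes R$, the Lang equation $\Fr(u)=Au$ defines an \'etale torsor under the finite group $1+\fa$.
A solution $u$ gives a homomorphism $\rho_A:\pi_1({\rm Spec}\, R) \to 1+\fa$ by the rule $\gamma(u)=u\rho_A(\gamma)$.

The proof of the next lemma is in the spirit of Fontaine's ramification criterion \cite{Fo}.
Exact breaks for certain Lang equations are computed in \cite{Abr, Im}.

\begin{lemma} \label{Llang}
Let $E=\kappa((t))$ with $\kappa$ algebraically closed and $v(t)=1$.
Suppose $d>0$ and $A \in 1+\sum_{i \geq 1} \fa^i \otimes \{a \in E : v(a) \geq -id\}$.
Then $\rho_A$ modulo $\fa^{w+1}$ has conductor at most $wd$.
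\end{lemma}

\begin{proof}
Work modulo $\fa^{w+1}$, with a basis of $\fa$ adapted to the powers of $\fa$.
For $c \geq 0$ and coefficients in any valued extension of $E$, let
$$N_c=\sum_{i=1}^w \fa^i \otimes \{a : v(a) \geq c-id\}.$$
Then $N_cN_{c'} \subset N_{c+c'}$, so $1+N_0$ is a group and normalizes $1+N_c$.
Let $u$ solve the Lang equation.
By induction on $i$, a coordinate $y$ of $u$ in degree $i$ satisfies $v(y^p-y) \geq -id$, and hence $v(y) \geq -id$.
Thus $u \in 1+N_0$.

Let $L=\kappa((\varpi))$ be generated over $E$ by the coordinates of $u$, and let $I$ be its Galois group, on which $\rho_A$ is injective.
Suppose the conductor $\sigma$ of $L/E$ exceeds $wd$.
Choose $g \neq 1$ in $I$ with $j(g)=j$ maximal.
Define a continuous $\kappa$-algebra map
$$\alpha:L \to \kappa[s]((\varpi)), \qquad \alpha(\varpi)=\varpi+s(g\varpi-\varpi).$$
It specializes to the identity at $s=0$ and to $g$ at $s=1$.

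Write $t=\Phi(\varpi)$.
By Weierstrass preparation, $\Phi(T)-t$ is a unit times $\prod_{h \in I}(T-h\varpi)$.
Substituting $T=\alpha(\varpi)$ and using (\ref{Eherbrand}) gives $v(\alpha(t)-t) \geq 1+\sigma$.
Hence $v(\alpha(a)-a) \geq v(a)+\sigma$ for all $a \in E$.
It follows that
$$C=u^{-1}A^{-1}\alpha(A)u \in 1+N_\sigma.$$
Since $\sigma>wd$, we have $C \equiv 1 \bmod \varpi$.

The element $\beta=u^{-1}\alpha(u)$ satisfies $\Fr(\beta)=C\beta$.
So does the convergent product $\beta_0=C^{-1}\Fr(C)^{-1}\Fr^2(C)^{-1}\cdots$, which is $1$ modulo $\varpi$.
Therefore $\beta_0^{-1}\beta$ is fixed by $\Fr$, and so has coordinates in $\FF_p$.
Setting $s=0$ shows that it equals $1$.
Setting $s=1$ now gives $\rho_A(g) \equiv 1 \bmod \varpi$.
Thus $\rho_A(g)=1$, a contradiction.
\end{proof}

Call a polynomial over $k$ {\it reduced} if none of its monomials is a $p$th power; in particular it has no constant term.
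By Artin--Schreier theory, every homomorphism $\pi_1(\Aff^N) \to \FF_p$ is given by a unique reduced polynomial.

\begin{lemma} \label{Ldegree}
Let $a \in k[\xi_1,\ldots,\xi_N]$ be reduced and let $w \geq 1$ be an integer.
Suppose that, whenever the $\xi_i$ are replaced by polynomials in $x$ of degree at most $d$, the resulting Artin--Schreier class has conductor at most $wd$.
Then $\deg a \leq w$.
\end{lemma}

\begin{proof}
Suppose $a \neq 0$, and let $a_m$ be its leading form, of degree $m$.
Some partial derivative of $a_m$ is nonzero.
Take $d=p^2$ and substitute $\xi_i=c_ix^d+b_ix^{d-1}$.
The result has degree at most $md$, and its coefficient of $x^{md-1}$ is $\sum b_i\,\partial_ia_m(c)$.
This is nonzero for suitable $b$ and $c$.
The term $x^{md}$ is equivalent to one of degree at most $md/p<md-1$, so the conductor is $md-1$.
Thus $md-1 \leq wd$ and $m \leq w$.
\end{proof}

\subsection{A non-abelian analogue of the Witt vector cover}

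\begin{proposition} \label{Puniversal}
Let $F$ be a finite group of order prime to $p$ acting on $S$.
Let $\Omega$ be a finite $F$-set and let $\omega \mapsto g_\omega$ be an equivariant map $\Omega \to S$.
Let $\Aff^\Omega$ be the affine $k$-space with coordinates $\xi_\omega$, permuted by $F$.
There is an $F$-equivariant homomorphism $\rho:\pi_1(\Aff^\Omega,0) \to S$ such that:
\begin{description}
\item{(i)} the restriction of $\rho$ to the $\omega$th coordinate axis is $\tau_{g_\omega}$;
\item{(ii)} for each homomorphism $\lambda:S \to \FF_p$, the class $\lambda\rho$ is given by $\sum_\omega \lambda(g_\omega)\xi_\omega$;
\item{(iii)} if $\kappa \supset k$ is algebraically closed, the pullback of $\rho$ by a $\kappa((t))$-point whose coordinates have valuation at least $-d$ has conductor at most $z(S)d$.
\end{description}
\end{proposition}

\begin{proof}
Let $R_i$ be the space of polynomials in the $\xi_\omega$ of degree at most $i$ with no constant term.
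Say that $A$ is {\it bounded} if it is $F$-invariant and lies in $1+\sum_i \fa^i \otimes R_i$.
For such $A$, normalize $\rho_A$ by $u(0)=1$; it is then $F$-equivariant.
By induction on $w$ we find a bounded $A$ such that, modulo $\fa^w$, the map $\rho_A$ takes values in the image of $S$ and satisfies (i).
For $w=1$, take $A=1$.

Suppose $A$ works for $w$.
Let $V=\fa^w/\fa^{w+1}$, and regard $L=S_w/S_{w+1}$ as a subspace of $V$ through $g \mapsto g-1$.
Adding an element $a \in \fa^w \otimes R_w$ to $A$ changes $\rho_A$ modulo $\fa^{w+1}$ by the $V$-valued Artin--Schreier class of $a$.

Modulo $\fa^{w+1}$, the values of $\rho_A$ lie in the product of $S/S_{w+1}$ and the central subgroup $1+V$.
These two groups intersect in $L$.
Passing to the quotient by $S/S_{w+1}$ gives an equivariant homomorphism $\pi_1(\Aff^\Omega,0) \to V/L$.
By Lemmas \ref{Llang} and \ref{Ldegree}, its reduced polynomial has degree at most $w$.
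This polynomial is $F$-invariant, by uniqueness.
As $p \nmid |F|$, it lifts to an invariant element of $\fa^w \otimes R_w$, which we subtract from $A$.
Now $\rho_A$ takes values in $S/S_{w+1}$ modulo $\fa^{w+1}$.

On the $\omega$th axis, this homomorphism differs from $\tau_{g_\omega}$ by a homomorphism to $L$, given by a reduced polynomial $e_\omega(\xi_\omega)$.
If $g_\omega$ has order $p^a>1$ in $S/S_{w+1}$, then $p^{a-1} \leq w$, because $g_\omega^{p^{a-1}} \in S_{p^{a-1}}$.
So $\tau_{g_\omega}$ modulo $S_{w+1}$ has conductor at most $w$.
The same holds for $\rho_A$ on the axis, by Lemma \ref{Llang}.
Hence $\deg e_\omega \leq w$.
The sum $\sum_\omega e_\omega(\xi_\omega)$ is $F$-invariant, and subtracting an invariant lift of it from $A$ completes the induction.

For large $w$ we obtain $\rho=\rho_A$ with values in $S$ and satisfying (i).
Since $S$ embeds in $(1+\fa)/(1+\fa^{z(S)+1})$, Lemma \ref{Llang} gives (iii).
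Finally, $\lambda$ factors through $S/S_2$, so $\lambda\rho$ is given by a linear form, by Lemmas \ref{Llang} and \ref{Ldegree}.
Its coefficients are determined by (i), which gives (ii).
\end{proof}

\section{Critical groups} \label{Scritical}

For a finite group $H$ with Sylow $p$-subgroup $S$, let $H(S)$ be the subgroup generated by the quasi-$p$ subgroups $L \neq H$ such that $L \cap S$ is a Sylow $p$-subgroup of $L$.
Call $H$ {\it critical} if it is a nontrivial quasi-$p$ group, has no nontrivial normal $p$-subgroup, and satisfies $H(S) \neq H$.
In this section we prove:

\begin{proposition} \label{Pcritical}
Every critical group is the group of a tail over $k$ with inertia group of order $p$ and conductor less than $2p^2$.
\end{proposition}

\subsection{The structure of critical groups}

\begin{lemma} \label{Lembedded}
Let $H$ be critical and let $N$ be the normalizer of $H(S)$.
\begin{description}
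\item{(i)} The subgroup $N$ is proper, and each element of order $p$ lies in exactly one conjugate of $N$.
\item{(ii)} If $P \subset N$ is a nontrivial $p$-subgroup, then $N$ contains $N_H(P)$ and every proper quasi-$p$ subgroup of $H$ containing $P$.
\item{(iii)} The group $H$ is generated by two elements of order $p$.
\end{description}
\end{lemma}

\begin{proof}
We first show that $H(S')=H(S'')$ for Sylow $p$-subgroups with $Q=S' \cap S'' \neq 1$, by descending induction on $|Q|$.
Suppose $S' \neq S''$.
The group $L=p(N_H(Q))$ is a proper quasi-$p$ subgroup.
Choose a Sylow $p$-subgroup $T$ of $H$ containing a Sylow $p$-subgroup of $L$ that contains $N_{S'}(Q)$.
Then $N_{S''}(Q) \subset T^l$ for some $l \in L$.
Both $S' \cap T$ and $S'' \cap T^l$ are larger than $Q$, and $l \in H(T)$.
Hence $H(S')=H(T)=H(T^l)=H(S'')$.

So for a nontrivial $p$-subgroup $P$ we may define $H(P)=H(S')$, for any Sylow $p$-subgroup $S' \supset P$.
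This group is normalized by $N_H(P)$ and contains every proper quasi-$p$ subgroup containing $P$.
In particular $S \subset H(S) \subset N$.
If $P \subset N$, then $P$ is $N$-conjugate to a subgroup of $S$, so $H(P)=H(S)$.
This proves (ii).
It also shows that if $N \cap N^h$ contains an element of order $p$, then $H(S)=H(S)^h$ and $h \in N$.
If $N=H$, then $H(S)$ is a normal subgroup containing $S$, and so equals $H$; this is excluded.
Thus (i) holds.
For (iii), take $a \in S$ of order $p$ and $h \notin N$.
Then $a^h \notin N$, so $\langle a,a^h \rangle=H$ by (ii).
\end{proof}

\begin{lemma} \label{Lrankone}
Let $H$ be critical.
If $p=2$, then $H$ is dihedral of twice odd order.
If $p$ is odd, then $S$ is cyclic.
\end{lemma}

\begin{proof}
The case $p=2$ follows from Lemma \ref{Lembedded}(iii).
Suppose $p$ is odd and $S$ is not cyclic, so that $S$ contains a subgroup $E \simeq (\ZZ/p)^2$.
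Let $O$ be the largest normal subgroup of $H$ of order prime to $p$.
By coprime action, $O$ is generated by its centralizers of nontrivial elements of $E$, so $O \subset N$.
By Lemma \ref{Lembedded}, $H$ has no proper nontrivial normal quasi-$p$ subgroup.
Hence $\bar H=H/O$ is simple.
The image $\bar N$ of $N$ is strongly $p$-embedded in $\bar H$.
Moreover, every proper quasi-$p$ subgroup of $\bar H$ lies in a conjugate of $\bar N$, since it is the image of such a subgroup of $H$.

The simple groups with noncyclic Sylow $p$-subgroups and a strongly $p$-embedded subgroup are known \cite[Thms.\ 7.6.1, 7.6.2]{GLS}; see also \cite[Props.\ 2.5, 2.7]{PS}.
For odd $p$ they are listed below, with $q$ a power of $p$.
In each case the normalizers of the nontrivial subgroups of a Sylow $p$-subgroup generate a maximal subgroup, which is therefore $\bar N$.
The last column gives a proper quasi-$p$ subgroup $L$ of $\bar H$ (see \cite{Atlas} for the individual groups).
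$$
\begin{array}{llll}
p & \bar H & \bar N & L \\ \hline
\text{odd} & {\rm PSL}_2(q),\ q>p & \text{Sylow normalizer} & {\rm PSL}_2(p) \\
\text{odd} & {\rm PSU}_3(q) & \text{Sylow normalizer} & {\rm SL}_2(q) \\
3 & {}^2G_2(q),\ q>3 & \text{Sylow normalizer} & {\rm PSL}_2(q) \\
3 & {\rm PSL}_3(4),\ M_{11} & \text{Sylow normalizer} & A_6 \\
5 & {}^2F_4(2)',\ McL & \text{Sylow normalizer} & A_6 \\
11 & J_4 & \text{Sylow normalizer} & M_{24} \\
\geq 5 & A_{2p} & ({\rm Sym}_p \wr {\rm Sym}_2) \cap A_{2p} & A_{p+1} \\
5 & Fi_{22} & {\rm Aut}(\Omega_8^+(2)) & M_{22}
\end{array}
$$
In the first six rows, every quasi-$p$ subgroup of $\bar N$ is a $p$-group, and $L$ is not.
In the seventh, quasi-$p$ subgroups of $\bar N$ have orbits of size at most $p$.
In the last, $11 \nmid |\bar N|$.
So $L$ lies in no conjugate of $\bar N$, a contradiction.
\end{proof}

For $p=2$, Proposition \ref{Pcritical} now follows.
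Compose the cover $y^2+y=x^3$ of the $x$-line with an isogeny onto this elliptic curve whose kernel is cyclic of odd order $m$.
The result is a dihedral tail of degree $2m$, with inertia of order $2$ and conductor $3$.
For the rest of this section, $p$ is odd and $H$ is critical.

\subsection{A degenerate cover with two branch points}

Let $a_1$ and $a_2$ be generators of $H$ of order $p$.
Let $K_0$ be the completed algebraic closure of $k((\epsilon))$.
Over the disc $|\epsilon|<|x| \leq \infty$, take the $\langle a_1 \rangle$-cover $y^p-y=x$.
Over the disc $|x|<1$, take the $\langle a_2 \rangle$-cover $y^p-y=\epsilon/x$.
Both split over the annulus $|\epsilon|<|x|<1$.
Inducing and gluing gives a connected $H$-cover $\phi:Y \to \PP^1$, branched only at $\infty$ and $0$, with these local equations.

We now change the absolute value.
Take an absolute value on $k(\epsilon)$ which is trivial on $k$ and has $|\epsilon|>1$.
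Extend it to $K_0$, let $K$ be the completion, and regard $\phi$ as a cover over $K$.
Fix a lifting of the residue field $\kappa$ to a subfield of $K^\circ$.

By simultaneous semistable reduction (see \cite[\S 3]{CTT}), there is a finite tree $\Gamma \subset \PP^1$ containing the segment $[0,\infty]$ such that $\Gamma_Y=\phi^{-1}(\Gamma)$ is a skeleton of $Y$.
Its vertices other than $0$ and $\infty$ have type $2$.
For a type $2$ vertex $y$ of $\Gamma_Y$, let $Q_y$ be the kernel of the action of the stabilizer of $y$ on the residue curve $C_y$. This is a $p$-group.
For an open edge $e$, let $I_e$ be its stabilizer.
If $e$ is adjacent to $y$, then $Q_y \subset I_e$, and $I_e/Q_y$ is the stabilizer of the corresponding point of $C_y$.
So $I_e$ has a normal Sylow $p$-subgroup, which is cyclic by Lemma \ref{Lrankone}.

Call $y$ {\it wild} if $Q_y \neq 1$, and call $e$ {\it wild} if $p$ divides $|I_e|$.
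The points above $0$ and $\infty$ also count as wild, and we use the same term for images in $\Gamma$.
Each wild vertex or edge determines a unique subgroup of order $p$.
All edges at a wild vertex are wild and determine the same subgroup.

Let $\Gamma_0$ be the connected component of the wild part of $\Gamma$ that contains $\infty$.
It is open in $\Gamma$.
Its boundary consists of vertices $\eta_1,\ldots,\eta_t$ which are not wild, each adjacent to exactly one edge of $\Gamma_0$.
Let $D_i=\{|x_i| \leq 1\} \subset \Aff^1$ be the closed disc with boundary point $\eta_i$, where $x_i$ is a linear function of $x$.

Let $V$ be a connected component of $\phi^{-1}(\PP^1-\bigcup D_i)$ and let $M$ be its stabilizer.
Since $V$ retracts onto a component of $\phi^{-1}(\Gamma_0)$, all its edges determine the same subgroup $Z$ of order $p$.
Thus $Z$ is normal in $M$.
For each $i$, choose an edge in $V$ ending at a vertex $y_i$ above $\eta_i$.
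Let $I_i \subset M$ be the stabilizer of the edge and $H_i$ that of $y_i$.
Then $C_{y_i} \to \PP^1_\kappa$ is an $H_i$-cover with inertia group $I_i \supset Z$ at a point above $\infty$.
Let $\sigma_i$ be its conductor there.

\begin{lemma} \label{Lvanishing}
No $D_i$ contains $0$.
Each $C_{y_i}$ is a tail, and over $D_i$ the cover $\phi$ is induced from this tail.
Furthermore, $\sum_i(\sigma_i-1)=2$.
\end{lemma}

\begin{proof}
Suppose $0 \notin D_i$.
The ring of power-bounded functions on $\phi^{-1}(D_i)$ is finite over $K^\circ\langle x_i \rangle$, and is free because its reduction is torsion-free over $\kappa[x_i]$.
Its discriminant is a unit of $K\langle x_i \rangle$, and has norm $1$ since $\eta_i$ is not wild.
So this ring is \'etale over $K^\circ\langle x_i \rangle$.
Hence $C_{y_i}$ is a tail, and it induces $\phi$ over $D_i$ by (P1).
By Lemma \ref{Lrh}, $\sigma_i \geq 1$.

For a finite separable morphism $\psi:Y \to Y'$, let $\Delta_\psi \geq 0$ be minus the logarithm of the different function of \cite[\S 4]{CTT}.
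It is continuous along segments and vanishes at type $2$ points with separable residue extension.
Where $\psi$ is an \'etale map of annuli with coordinates $s$ and $s'$, it equals $-\log|d\log s'/d\log s|$, and so is linear.
At a type $2$ point $y$ it satisfies the local Riemann--Hurwitz formula \cite[Thm.\ 4.5.4]{CTT}:
\begin{equation} \label{Elocalrh}
2g(y)-2-n_y(2g(\psi(y))-2)=\sum_{e}(\slope_e\Delta_\psi+n_e-1).
\end{equation}
Here $e$ runs over the directions at $y$, the integers $n_y$ and $n_e$ are local degrees, and $g(y)$ is the genus of $C_y$.
A direction corresponding to an \'etale map of open discs contributes $0$.

Let $\psi:Y \to Y/Z$ be the quotient map.
On $V \cap \Gamma_Y$, put
$$\delta=\Delta_\phi+\Delta_\psi/(p-1).$$
This function is $M$-invariant, so it descends to $\Gamma_0$.
Let $y \in V$ be a vertex of type $2$.
For $\psi$, the residue extension at $y$ is purely inseparable and all local degrees equal $p$.
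So (\ref{Elocalrh}) for $\psi$, divided by $p-1$, reads
$$2-2g(y)=\sum_e(\slope_e\Delta_\psi/(p-1)+1).$$
Adding (\ref{Elocalrh}) for $\phi$ gives $2n_y=\sum_e(\slope_e\delta+n_e)$, where the local degrees are now those of $\phi$ and $e$ runs over the edges at $y$.
The map $\phi$ multiplies the length of $e$ by $n_e$, and $n_y/n_e$ edges at $y$ have the same image as $e$.
Therefore, at each type $2$ vertex of $\Gamma_0$,
\begin{equation} \label{Ebalance}
\sum_{e}(\slope_e\delta+1)=2,
\end{equation}
where $e$ now runs over the edges of $\Gamma_0$ at that vertex.

Orient $\Gamma_0$ away from $\infty$, and let the {\it flux} of an edge be $-1$ minus the slope of $\delta$ on it.
Equation (\ref{Ebalance}) says that the flux entering a vertex equals the total flux leaving it.
The local equation at $\infty$ shows that $\delta=\log|x|$ on the first edge, which therefore has flux $0$.

At $y_i$, both $\Delta_\phi$ and $\Delta_\psi$ vanish.
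Their slopes along the chosen edge can be read from the residue extensions.
They are $\sum_{h \neq 1}j(h)$ and $(p-1)j$ respectively, with notation as in (\ref{Eherbrand}) for the group $I_i$, since $Z$ is its last nontrivial ramification group.
So $\delta$ leaves $\eta_i$ with value $0$ and slope $\sigma_i$.
The edge ending at $\eta_i$ thus has flux $\sigma_i-1$.

It follows that every edge of $\Gamma_0$ off the segment $[0,\infty]$ has nonnegative flux.
Hence every edge of $\Gamma_0$ on the segment has flux at most $0$, and $\delta \geq \log|x|$ along it.
Since $\delta$ vanishes at the $\eta_i$, all points of the segment with $|x|>1$ are wild.
Interchanging $0$ and $\infty$, all points of the segment with $|\epsilon/x|>1$ are wild.
As $|\epsilon|>1$, the whole segment lies in $\Gamma_0$, and no $D_i$ contains $0$.
On the edge ending at $0$ we have $\delta=\log|\epsilon/x|$, so its flux is $-2$.
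Conservation of flux now gives $\sum_i(\sigma_i-1)=2$.
\end{proof}

Since $Y$ is connected, $H$ is generated by $M$ and the $H_i$.
Choose the subgroup $N$ of Lemma \ref{Lembedded} to contain $Z$.
Then $N$ contains $M$ and every $H_i$ different from $H$.
So some $H_i$, say $H_1$, equals $H$.
By Lemma \ref{Lrh}, $\sigma_1>1$.

Let $\theta_i$ be the type of the $i$th tail and let $b_i \in K$ be the zero of $x_i$.

\begin{lemma} \label{Ltame}
There is an $M$-cover $T$ of $\PP^1_K$ which is \'etale outside the points $b_i$ with $\sigma_i>1$, and is tame with monodromy $\theta_i$ at each of these points.
\end{lemma}

\begin{proof}
By (P2) and (P3), we can glue to $V$, over each $D_i$, the $M$-cover induced from the Katz--Gabber cover of the $i$th tail.
The resulting $M$-cover is tame at $b_i$ with monodromy $\theta_i$.
Its only other branch points are $0$ and $\infty$, where the inertia group is $Z$.
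Apply Lemma \ref{Llift} to its quotient by $Z$, with trivial local lifts at $0$ and $\infty$ and with $\theta_i$ at $b_i$.
If $\sigma_i=1$, then $\theta_i$ is trivial by Lemma \ref{Lrh}.
\end{proof}

From now on we discard the indices with $\sigma_i=1$.

\subsection{A cover with one branch point}

We first replace the tails by ones whose wild inertia has order $p$.

\begin{lemma} \label{Lshrink}
For each $i$ there is a tail over $\kappa$, with group $H_i' \subset H_i$ and inertia group $I_i' \subset I_i$, such that:
\begin{description}
\item{(i)} the Sylow $p$-subgroup of $I_i'$ is $Z$, and the type is $I_i$-conjugate to $\theta_i$;
\item{(ii)} the conductor $\sigma_i'$ satisfies $\sigma_i'+1 \leq p^2(\sigma_i-1)$;
\item{(iii)} $H_1'=H$.
\end{description}
\end{lemma}

\begin{proof}
Drop the index $i$.
Write $I=\ZZ/p^a \rtimes \ZZ/m$, with upper jumps $u_1<\cdots<u_a=\sigma$.
By Theorem \ref{TOP} and Lemma \ref{Lvanishing}, $1+1/(p-1) \leq \sigma \leq 3$.
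If $a=1$, keep the tail; then $(\sigma+1)/(\sigma-1) \leq 2p-1 \leq p^2$.

Suppose $a \geq 2$, and let $u=u_{a-1}$.
By Theorem \ref{TOP}(i), $c=\sigma-u$ is an integer, so $c \in \{1,2\}$.
Moreover $(p-1)u$ is a positive integer not exceeding $c$.
If $a \geq 3$, then $(p-1)u \geq p$, which is impossible.
So $a=2$ and $u=1/m_0$, where $m_0$ is $p-1$ or $(p-1)/2$.

Let $L/\kappa((1/x))$ be the local extension of the tail.
By Theorem \ref{TOP}(ii), $L^Z$ contains a root $y$ of $y^p-y=\alpha x^{1/m_0}$ for some $\alpha \in \kappa^*$.
The element $w=y^{m_0}$ satisfies
$$\alpha^{m_0}x=w\,(w^{(p-1)/m_0}-1)^{m_0}.$$
This expresses $x$ as a polynomial in $w$ of degree $p$.
Pull the tail back by this polynomial.
Its local extension becomes $L/\kappa((1/w))$, whose group $I'$ has index $p$ in $I$ and contains $Z$.
By Herbrand's formula, the lower jump of $Z$ is $m(u+pc)$, so the new conductor is $\sigma'=u+pc$.
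If $c=1$, then $u=1/(p-1)$ and $(\sigma'+1)/(\sigma-1)=p^2$.
If $c=2$, this ratio is at most $2p+1 \leq p^2$.

Choose $f \geq 1$ with $p^f \equiv 1 \bmod m$, and pull back further by the $p^{f-1}$st power map.
This map is radicial, so it changes neither the group nor the filtration.
The composite polynomial has degree $p^f$, so the tame character at $\infty$ is that of the original tail.
The type is therefore conjugate to $\theta$.
We take the new tail to be the component through the chosen point.

It remains to show that the pullback is connected when the tail has group $H$.
The Galois closure of the degree $p$ polynomial has group $\ZZ/p \rtimes \ZZ/m_0$, whose only possible nontrivial quasi-$p$ quotient is $\ZZ/p$.
But $H$ is generated by elements of order $p$, and these are $p$th powers because $S$ is cyclic of order at least $p^2$.
So $H$ has no quotient $\ZZ/p$, and the two covers are linearly disjoint.
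\end{proof}

\begin{proof}[Proof of Proposition \ref{Pcritical}]
We may take $\theta_i$ to be the type of the $i$th new tail.
Forget the absolute value on $K$, and let $K'$ be the completed algebraic closure of $K((\varepsilon))$, with $K$ trivially valued.

Twisting the normal subgroup $Z$ of $M$ by the cover $T$ of Lemma \ref{Ltame} gives a tame rank one $\FF_p$-local system $\mathcal Z$ on the complement of the $b_i$.
By Kummer theory, $\mathcal Z$ is the kernel of $y \mapsto y^p-y$ on the line bundle $\Theta\CO$, where
$$\Theta=\prod_i(x-b_i)^{\nu_i}, \qquad 0 \leq \nu_i<1, \quad (p-1)\nu_i \in \ZZ.$$
The sum of the $\nu_i$ is an integer, since $T$ is unramified at $\infty$.
Each $h \in \Theta K'[x]$ defines a $\mathcal Z$-torsor $y^p-y=h$.
Twisting $T$ by it gives an $M$-cover $T_h$.
This cover is \'etale outside $\infty$ and the $b_i$.
At $\infty$ its inertia group is contained in $Z$ and its conductor is at most $\deg h$.

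Let $\varepsilon_i=\varepsilon^{1/\sigma_i'}$, and take new coordinates $x_i=(x-b_i)/\varepsilon_i$.
The discs $|x_i| \leq 1$ are disjoint, and over the $i$th one $T$ is induced from the Kummer cover with monodromy $\theta_i$.
The Katz--Gabber cover of the $i$th new tail is the twist of the same Kummer cover by a torsor $y^p-y=f_i(x_i)$, with $f_i \in x_i^{\nu_i}\kappa[x_i]$ of degree $\sigma_i'$.
Here the exponent is $\nu_i$ because it is determined by the action of $\theta_i$ on $Z$.

By Hermite interpolation, there is $q \in K'[x]$ of degree less than $\sum_i(\sigma_i'-\nu_i+1)$ such that $h=\Theta q$ satisfies
$$h \equiv f_i(x_i) \bmod (x-b_i)^{\sigma_i'+1} \quad \text{for all } i.$$
The interpolation matrix has entries in $K$, and the prescribed coefficients have absolute value at most $|\varepsilon|^{-1}$.
So the coefficients of $q$ obey the same bound.
On $|x_i| \leq 1$ we therefore have
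$$|h-f_i(x_i)| \leq |\varepsilon|^{-1}|\varepsilon_i|^{\sigma_i'+1}=|\varepsilon_i|<1.$$
Thus $h$ and $f_i(x_i)$ define isomorphic torsors there, and over this disc $T_h$ is induced from the Katz--Gabber cover of the $i$th new tail.

Since $H_1'=H$, Lemma \ref{Linsert} gives a connected $H$-cover which is \'etale over $\Aff^1$.
Its inertia group is contained in $Z$, and so equals $Z$.
By Lemmas \ref{Lshrink} and \ref{Lvanishing}, its conductor is at most
$$\deg h \leq \sum_i(\sigma_i'+1)-1 \leq p^2\sum_i(\sigma_i-1)-1=2p^2-1.$$
Specializing to $k$ finishes the proof.
\end{proof}

\section{Main results} \label{Smain}

\subsection{Generation by subgroups with small conductor}

Let $G$ be a finite group with Sylow $p$-subgroup $S$.
Call a subgroup $H \subset G$ {\it basic} if it is the group of a tail over $k$ with the following property.
The inertia group is generated by an element $g \in S$, and the Katz--Gabber cover is the pullback of $\tau_g$ by a polynomial $f$ of degree less than $2p^2$.

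\begin{proposition} \label{Pgenerate}
A quasi-$p$ group $G$ is generated by $S$ and at most $\log_{p+1}[G:S]$ basic subgroups.
\end{proposition}

\begin{proof}
Say that $H \subset G$ has {\it critical type} if $H \cap S$ is a Sylow $p$-subgroup of $H$ and $H/Q$ is critical for some normal $p$-subgroup $Q$ of $H$.
We claim that $G$ is generated by $S$ and subgroups of critical type, and argue by induction on $|G|$.
If $G$ has a nontrivial normal $p$-subgroup, apply the claim to the quotient and take preimages.
If $G$ is trivial or critical, there is nothing to prove.
Otherwise $G=G(S)$, and we apply the claim to each of the proper subgroups that generate $G(S)$.

Let $H$ have critical type, with $Q$ as above.
Proposition \ref{Pcritical} gives a surjection $\pi_1(\Aff^1) \to H/Q$.
Its restriction at $\infty$ is the pullback of $\tau_{\bar g}$ by a reduced polynomial $f$ of degree less than $2p^2$, where $\bar g$ has order $p$.
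After conjugating, we can lift $\bar g$ to some $g \in H \cap S$.
By Lemma \ref{Llift}, the surjection lifts to a homomorphism to $H$ whose restriction at $\infty$ is the pullback of $\tau_g$ by $f$.
Its image $H'$ is basic, and $H=QH' \subset \langle S,H' \rangle$.
Hence $G$ is generated by $S$ and basic subgroups.

Adjoining basic subgroups one at a time gives a strictly increasing chain of quasi-$p$ groups $S=G_0 \subset G_1 \subset \cdots \subset G_s=G$.
The quasi-$p$ group $G_i$ acts nontrivially on $G_i/G_{i-1}$, so this set has at least $p$ elements.
Its size is prime to $p$.
Thus $[G:S] \geq (p+1)^s$.
\end{proof}

\subsection{The bound on the conductor} \label{Sbound}

\begin{proof}[Proof of Theorem \ref{Tmain}]
By the Frattini argument and the Schur--Zassenhaus theorem, there is a subgroup $F \subset N_G(S)$ of order prime to $p$ with $G=p(G)F$.
Lifting generators of $G/p(G)$, we may assume that $F$ is generated by $2g+r-1$ elements.
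By \cite[XIII, Cor.\ 2.12]{SGA1}, there is a connected $F$-cover $\psi:W \to X$ which is \'etale outside $B$.

By Proposition \ref{Pgenerate}, $p(G)=\langle S,H_1,\ldots,H_s \rangle$ with $s \leq n$ and each $H_i$ basic.
Let $g_i$ and $f_i$ be the element and polynomial attached to $H_i$.
Choose further elements $g_{s+1},\ldots,g_m$ generating $S$.
Apply Proposition \ref{Puniversal} to $\Omega=F \times \{1,\ldots,m\}$, with $g_{(\gamma,i)}=\gamma g_i\gamma^{-1}$.
Since $\rho$ is equivariant, the action of $S$ on the corresponding torsor over $\Aff^\Omega$ extends to $M=S \rtimes F \subset G$, compatibly with the action of $F$ on $\Aff^\Omega$.

Let $K$ be the completed algebraic closure of $k((\varepsilon))$, and let $d=2g+r+2p^2s$.
Any $\xi_1,\ldots,\xi_m \in H^0(W_K,\CO(d\,\psi^*x_0))$ define an $F$-equivariant map
$$\Xi:W_K-\psi^{-1}(x_0) \to \Aff^\Omega, \qquad \Xi_{(\gamma,i)}=\xi_i \circ \gamma^{-1}.$$
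Pulling back the torsor by $\Xi$ gives an $M$-cover $T$ of $X_K$, \'etale outside $B$ and tame outside $x_0$.
If $\psi$ has ramification index $e$ above $x_0$, the coordinates of $\Xi$ have poles of order at most $de$.
By Proposition \ref{Puniversal}(iii), $T \to W_K$ has conductor at most $z(S)de$ there.
So $T \to X_K$ has conductor at most $z(S)d$ at $x_0$.
It remains to choose the $\xi_i$ so that $T$ is connected and Lemma \ref{Linsert} applies.

Choose distinct $k$-points $b_1,\ldots,b_s,b',b''$ of $X-B$.
For each $i \leq s$, choose a uniformizer $t_i$ at $b_i$ and a point $w_i \in W$ above $b_i$.
Let $x_i=t_i/\varepsilon$, and let $D_i$ be the disc $|x_i| \leq 1$ around $b_i$.
The divisor
$$\psi^*\Big(d\,x_0-2p^2\sum_i b_i-b'-b''\Big)$$
has degree $(2g-2+r)|F|$, which exceeds $2g_W-2$.
By Riemann--Roch, there is a function in $H^0(W,\CO(d\,\psi^*x_0))$ with any prescribed expansions modulo $t_i^{2p^2}$ at the points above the $b_i$, and any prescribed values above $b'$ and $b''$.

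For $i \leq s$, choose $\xi_i$ with expansion $f_i(t_i/\varepsilon)$ at $w_i$ and expansion $0$ at all other points above $b_1,\ldots,b_s$, to this precision.
We can take $\xi_i=\sum_{l<2p^2}\varepsilon^{-l}\xi_{i,l}$ with $\xi_{i,l}$ defined over $k$.
On the discs above $D_1,\ldots,D_s$, the error in these expansions then has absolute value at most $|\varepsilon|^{1-2p^2}|\varepsilon|^{2p^2}<1$.

Choose also $\zeta \in H^0(W,\CO(d\,\psi^*x_0))$ which equals $1$ at one point above $b'$ and vanishes at all other points above $b_1,\ldots,b_s,b',b''$.
For $i>s$, let $\xi_i=c_i\zeta$, with $c_i \in k$ to be chosen.

On the disc above $D_i$ containing $w_i$, the coordinate $\Xi_{(1,i)}$ reduces to $f_i(x_i)$ and all other coordinates reduce to $0$.
By (P1) and Proposition \ref{Puniversal}(i), over $D_i$ the cover $T$ is induced from the Katz--Gabber cover of the tail for $H_i$.

The cover $T$ is connected provided that $\Xi^*(\lambda\rho) \neq 0$ for each nonzero homomorphism $\lambda:S \to \FF_p$.
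By Proposition \ref{Puniversal}(ii), this class is given by
$$v_\lambda+\sum_{i>s}c_i\,u_{\lambda,i}, \qquad \text{where } u_{\lambda,i}=\sum_{\gamma \in F}\lambda(\gamma g_i\gamma^{-1})\,\zeta \circ \gamma^{-1}$$
and $v_\lambda$ does not depend on the $c_i$.
The values above $b'$ and $b''$ show that each $u_{\lambda,i}$ is either zero or nonconstant, and that for each $\lambda$ some $u_{\lambda,i}$ is nonconstant.

If $u$ is nonconstant, then $cu$ has trivial Artin--Schreier class for only finitely many $c \in k$.
Indeed, let $\sum_l a_lt^{-l}$ be the principal part of $u$ at a pole.
Triviality forces $\sum_j(c\,a_{lp^j})^{1/p^j}=0$ for every $l$ prime to $p$, and one of these equations is nontrivial.
Now choose $c_{s+1},\ldots,c_m$ in turn.
For each $\lambda$, at the last index $i$ with $u_{\lambda,i} \neq 0$, only finitely many values of $c_i$ make the class trivial.
Avoiding these values makes $T$ connected.

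Since $G=\langle M,H_1,\ldots,H_s \rangle$, Lemma \ref{Linsert} gives a connected $G$-cover with the same ramification as $T$.
Specializing to $k$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cgenus}]
We may assume $G \neq 1$.
Take $g=0$ and $r=1$ in Theorem \ref{Tmain}.
By Lemma \ref{Lrh} and the inequality $z(S) \leq |S|/p$,
$$g_Y \leq |G||S|\Big(\frac{1}{2p}+pn\Big)<|G||S|(p+1)^n \leq |G|^2. \qedhere$$
\end{proof}

\subsection{Prescribed filtrations}

\begin{proof}[Proof of Theorem \ref{Tcyclic}]
Keep the notation of the proof of Theorem \ref{Tmain}, with $W=X=\PP^1$ and $x_0=\infty$.
By Hermite interpolation, we can take $\xi_1,\ldots,\xi_s$ to be polynomials of degree less than $2p^2s$.
Identify $S$ with $\ZZ/p^e$, and let the integer $a_i$ represent $g_i$.
If $p \nmid u_l$, let $h_l \in k[x]$ be a polynomial of degree $u_l$ vanishing at $b_1,\ldots,b_s$.
If $p \mid u_l$, let $h_l=0$.
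Let $T$ be the $S$-cover given by the Witt vector
$$(h_1,\ldots,h_e)+\sum_{i=1}^s a_i[\xi_i].$$
On $D_i$ this vector reduces to $a_i[f_i(x_i)]$.
So over $D_i$ the cover $T$ is induced from the Katz--Gabber cover of the tail for $H_i$.

By \cite[Thm.\ 1.1]{OP}, $p \nmid u_1$, and for $l>1$ either $u_l=pu_{l-1}$, or $u_l>pu_{l-1}$ and $p \nmid u_l$.
Modulo $p^l$, the shift of $[h_j]$ to the $j$th place has conductor $p^{l-j}u_j$ whenever $j \leq l$ and $h_j \neq 0$.
These numbers are distinct, and the largest is $u_l$.
Each $[\xi_i]$ has conductor at most $p^{l-1}\deg\xi_i<p^{l-1}u_1 \leq u_l$.
So $T$ is totally ramified at $\infty$, with upper jumps $u_1,\ldots,u_e$.
Now apply Lemma \ref{Linsert} and specialize to $k$.
\end{proof}

\section{Examples showing that the bounds are sharp} \label{Sexamples}

\begin{example}
Let $\ell \in \{2,3\}$ be different from $p$, and let $V$ be the $(p-1)$-dimensional augmentation submodule of $\FF_\ell[\ZZ/p]$.
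For $e \geq 1$ and $N \geq 0$, let $G=V^N \rtimes \ZZ/p^e$, where $\ZZ/p^e$ acts through $\ZZ/p$.
This group is quasi-$p$, with $z(S)=p^{e-1}$.
Every connected $G$-cover of $\PP^1$ which is \'etale over $\Aff^1$ has conductor at least $p^{e-1}(N+1)$.
\end{example}

\begin{proof}
Let $u_1<\cdots<u_e$ be the upper jumps of the $\ZZ/p^e$-quotient cover.
The $\ZZ/p$-quotient is a curve $C$ of genus $(p-1)(u_1-1)/2$ with one point above $\infty$.
The quotient $V^N \rtimes \ZZ/p$ of $G$ gives a connected $V^N$-cover of $C$ branched at most at that point.
This cover is abelian of order prime to $p$, so it is \'etale.
Hence $N(p-1) \leq (p-1)(u_1-1)$, and $u_e \geq p^{e-1}u_1 \geq p^{e-1}(N+1)$.
\end{proof}

For these groups $n \leq N(p-1)$, so the bound of Corollary \ref{Cgenus} is at most $2p^3 \cdot p^{e-1}(N+1)$.
Thus the conductor can be forced to grow like the product of $z(S)$ and $\log[G:S]$.
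The inequality $u_1 \geq N+1$ also shows that Theorem \ref{Tcyclic} requires a lower bound on $u_1$ that is linear in $n$.

\begin{example}
Let $G=\ZZ/p^e$, and let $Y \to \PP^1$ be a connected $G$-cover which is \'etale over $\Aff^1$.
Its upper jumps satisfy $u_i \geq p^{i-1}$.
The Riemann--Hurwitz formula $2g_Y-2=-2p^e+\sum_i(u_i+1)(p^i-p^{i-1})$ then gives
$$g_Y \geq \frac{(|G|-1)(|G|-p)}{2(p+1)}.$$
So, for every $p$, the exponent $2$ in Corollary \ref{Cgenus} is best possible.
\end{example}

\end{document}
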